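\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathrm{S}^1}
\newcommand{\Aff}{\mathrm{Aff}_+(\R)}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\avg}{avg}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}


\begin{document}

\title{Rigidity and flexibility for $C^1$ smoothings\\ of groups of piecewise affine homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We consider finitely generated groups of piecewise affine homeomorphisms of the circle or the interval, with arbitrary real slopes and break points. We show that if every point is expanded by some element, then the group is topologically conjugate to a group of $C^1$ diffeomorphisms if and only if every non-Abelian affine group contained in its pseudogroup is defined over a Pisot number. The conjugacy can then be chosen absolutely continuous. Expansion serves only to exclude a degenerate kind of fixed point, and the criterion holds for all groups without such points. In particular, a finitely generated piecewise affine group of the circle in which no nontrivial element fixes an interval pointwise is always $C^1$-smoothable.

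\section{Introduction}

\subsection{General panorama}

Every countable group of homeomorphisms of the circle or the closed interval is conjugate to a group of bi-Lipschitz maps \cite{DKN}. In class $C^1$ there are obstructions. The first is Thurston's stability theorem \cite{Thu}, and others were found in \cite{CC,Cal,Nav}. Bonatti, Monteverde, Navas and Rivas \cite{BMNR} showed that the topological dynamics of a solvable group may even determine the multipliers of its $C^1$ realizations. In the opposite direction, actions of groups of subexponential growth are semiconjugate to $C^1$ actions \cite{KMST}.

Let us call a group of homeomorphisms {\em smoothable} if it is topologically conjugate to a group of $C^1$ diffeomorphisms. As a test case for a general theory, \cite[Question 1.1]{BMNR} asks which groups of piecewise affine homeomorphisms are smoothable. The known answers concern particular groups. Ghys and Sergiescu \cite{GS} conjugated Thompson's groups $F$ and $T$ to groups of $C^\infty$ diffeomorphisms. For Stein's groups \cite{Ste}, smoothings were excluded in high regularity by Liousse \cite{Lio}, in class $C^2$ by Bonatti, Lodha and Triestino \cite{BLT}, and in class $C^r$, $r>1$, by Brum, Matte Bon, Rivas and Triestino \cite{BMRT}. The last two works also contain $C^1$ obstructions for piecewise affine groups of the compactified line, and \cite{BMRT} asks whether irrational slope groups, such as that of Cleary \cite{Cle}, are smoothable. For recent progress on the algebraic structure of piecewise affine groups, see \cite{DEKK}.

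Our purpose is to give a general criterion. We isolate one obstruction, which is local and arithmetic, and we prove that it is the only one, under a nondegeneracy assumption that holds for all expanding actions. Nothing is assumed on the slopes, the break points, the minimal sets or the algebraic structure of the group.

All maps preserve orientation, and piecewise affine homeomorphisms have finitely many break points. The left and right derivatives of $g$ are denoted by $D^-g$ and $D^+g$.

\subsection{Statements of results}

Let $G$ be a group of piecewise affine homeomorphisms of $\T=\R/\Z$ or of $[0,1]$. A map defined on an open interval is {\em locally in $G$} if each of its germs is the germ of an element of $G$. Recall that a {\em Pisot number} is an algebraic integer $\lambda>1$ whose other conjugates have modulus $<1$; the integers $\geq 2$ are included.

\begin{defi}
A subgroup $\Gamma$ of $\Aff$ {\em occurs in $G$} on a nonempty open interval $U$ if every $\gamma\in\Gamma$ is locally in $G$ on $U\cap\gamma^{-1}(U)$. It is {\em of Pisot type} if, for some Pisot number $\lambda$, it is conjugate in $\Aff$ to a subgroup of $\{x\mapsto\lambda^kx+d : k\in\Z,\ d\in\Q(\lambda)\}$.
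\end{defi}

We say that $G$ is {\em expanding} if every point has a neighborhood on which some element of $G$ has all its slopes $>1$.

\begin{thm}\label{t:exp}
{\em A finitely generated expanding group of piecewise affine homeomorphisms of the circle or the interval is smoothable if and only if every non-Abelian affine group occurring in it is of Pisot type.}
\end{thm}

This is a particular case of our main result, which needs some terminology. An open interval is {\em wandering} if no orbit meets it twice. A point $p$ is {\em singular} if some $g\in G$ fixes $p$ with $D^-g(p)\neq D^+g(p)$, and {\em right-contracted} if some $g\in G$ fixes $p$ with $D^+g(p)<1$. A singular point $p$ is {\em stray} if it is not right-contracted, and yet no interval $(p,p+\varepsilon)$ is wandering.

\begin{thm}\label{t:main}
{\em Let $G$ be a finitely generated group of piecewise affine homeomorphisms of the circle or the interval having no stray point. The following are equivalent:

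\noindent (i) $G$ is smoothable;

\noindent (ii) $G$ is smoothable by an absolutely continuous conjugacy;

\noindent (iii) every non-Abelian affine group occurring in $G$ is of Pisot type.}
\end{thm}

Both theorems follow from the next three propositions.

\begin{prop}\label{p:stray}
{\em A finitely generated expanding piecewise affine group has no stray point.}
\end{prop}

\begin{prop}\label{p:rigid}
{\em Every non-Abelian affine group occurring in a smoothable piecewise affine group is of Pisot type.}
\end{prop}

\begin{prop}\label{p:flex}
{\em A finitely generated piecewise affine group that has no stray point and satisfies (iii) is smoothable by an absolutely continuous conjugacy.}
\end{prop}

Most of the work goes into Proposition \ref{p:flex}. A first change of coordinates makes all singular points neutral, at the price of bounded discontinuities of the derivatives. A second one removes these discontinuities. The second step does not use the affine structure, and it also gives

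\begin{thm}\label{t:pC1}
{\em A finitely generated group of piecewise $C^1$ circle diffeomorphisms having no singular point is smoothable by an absolutely continuous conjugacy.}
\end{thm}

\subsection{Some comments and examples}

We begin with a class of groups for which the criterion is always satisfied.

\begin{cor}
{\em Let $G$ be a finitely generated group of piecewise affine circle homeomorphisms in which no nontrivial element is the identity on an interval. Then $G$ is smoothable.}
\end{cor}

Indeed, such a group has no stray point, and no non-Abelian affine group occurs in it by Lemma \ref{l:exists} below.

Next, suppose that $G$ is finitely generated and that all its affine pieces have the form $\lambda^kx+d$, with $\lambda$ a fixed Pisot number and $d\in\Q(\lambda)$. Adding finitely many maps of the same kind makes $G$ expanding, so $G$ is smoothable. This covers Cleary's golden ratio group. By contrast, $\Z[1/6]\rtimes\langle2,3\rangle$ occurs in Stein's group $F_{2,3}$ (see \cite{Ste}), which is therefore not smoothable. Similarly, by Lemma \ref{l:local}, if an irrational rotation of angle $\alpha$ and a map $f$ that is not a rotation generate a smoothable group, then the slopes of $f$ are powers of a Pisot number $\lambda$ with $\alpha\in\Q(\lambda)$.

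In general, condition (iii) cannot be read from the slopes. For instance, the conjugacy from the doubling map to any expanding piecewise affine covering of degree two turns $T$ into a piecewise affine group. This group is smoothable, although its slopes may be transcendental.

\begin{rem}
Finite generation is needed. Consider the group of all piecewise affine homeomorphisms of $[0,1]$ with rational break points and slopes in $2^\Z$. It is expanding and satisfies (iii). A smoothing would have an interior hyperbolic fixed point, by the $C^1$ version of Sacksteder's theorem \cite{DKN}. This point would be rational, and cutting the corresponding element there would give a non-differentiable element. (This is the argument used in \cite{BLT} for Monod's groups.)
\end{rem}

By reversing the orientation, Theorem \ref{t:main} also applies when there are no stray points in the mirror sense. Thus, among finitely generated groups, the question of \cite{BMNR} remains open only for those that satisfy (iii) and have stray points of both kinds. We know of no such group, but we have not been able to exclude them.

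\begin{question}
Can a finitely generated piecewise affine group have a stray point?
\end{question}

Let us indicate the origin of some of the ideas. Rigidity of multipliers comes from \cite{BMNR}, and it was first played against a singular point in \cite{BLT}. Those arguments use the fixed point at infinity of the affine group. Here this point is not available, and we use a random walk instead. Making break points neutral is the strategy of \cite{GS}. The dichotomy of \S\ref{s:discrete} is an elementary analogue of the theory of non-discrete pseudogroups \cite{Nak}, and its discrete side resembles the weak separation condition of \cite{LN}. Finally, the construction of \S\ref{s:queue} was suggested by Kochergin's method for finding continuous functions in a measurable cohomology class \cite{Koc}.

\section{On the local structure of piecewise affine groups}

We regard $[0,1]$ as an arc of a circle and extend all maps by the identity. This creates no stray point and no new non-Abelian affine group, so we may work on $\T$. Except in \S\ref{s:rigid}, the group $G$ has a finite symmetric generating set $\cG$. The letter $C$ stands for constants depending only on $G$ and on choices already made; further dependence is indicated, as in $C_g$.

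\subsection{Jumps}

The {\em jump} $J(g,x):=\log\big(D^+g(x)/D^-g(x)\big)$ satisfies $J(gh,x)=J(g,hx)+J(h,x)$.

\begin{lem}\label{l:jumps}
{\em (i) The singular points form finitely many orbits.

\noindent (ii) There is $J_0$ such that, given $g$ and $x$, one can write $g=g_1g_0$ with $g_0(x)=x$ and $|J(g_1,x)|\leq J_0$. In particular, $|J(g,x)|\leq J_0$ if $x$ is not singular.

\noindent (iii) Let two maps be locally in $G$ on an open interval, with no break at any singular point. If they agree on a subinterval, then they are equal.}
\end{lem}

\begin{proof}
The orbit of a singular point contains a break point of a generator, which gives (i). For (ii), let $g_1$ be given by a shortest word sending $x$ to $g(x)$. It uses each pair $(s,y)\in\cG\times\T$ at most once, so $J_0=\sum_{s,y}|J(s,y)|$ works. For (iii), let $x$ be an interior endpoint of a maximal interval of agreement, and let $g,g'\in G$ give the two germs at $x$. Then $g^{-1}g'$ is trivial on exactly one side of $x$. Hence $x$ is singular and $J(g,x)\neq J(g',x)$, a contradiction.
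\end{proof}

Notice also that the images of a wandering interval $V$ are pairwise disjoint or equal. Indeed, $V\cap g^{-1}(V)$ is the set of fixed points of $g$ in $V$, so it is open and closed in $V$.

\subsection{Discreteness versus affine groups}\label{s:discrete}

Call an open interval $I$ {\em non-discrete} if there are $g_n\in G$ that are affine and without fixed points on $I$, and converge to the identity on $I$. Iterating the $g_n^{\pm1}$, we see that every orbit meeting $I$ is dense in $I$. Hence $G\cdot I$ is an open invariant set in which all orbits are dense. We call it a {\em block}. Two blocks are disjoint or equal, and we denote their union by $W$.

\begin{lem}\label{l:discrete}
{\em Let $I$ be a compact interval whose interior contains two points outside $W$. Given $r>0$ and an interval of length $r$, there are at most $C_I$ affine maps on $I$ that are restrictions of elements of $G$, have slope in $[r,2r]$, and whose image meets the given interval.}
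\end{lem}

\begin{proof}
Otherwise, the pigeonhole principle gives pairs $f\neq f'$ of such maps with $f^{-1}f'$ arbitrarily close to the identity. On a fixed open interval containing the two points, the maps $f^{-1}f'$ are restrictions of elements of $G$. Along a subsequence, their fixed points converge in $\R\cup\{\infty\}$. Hence one of the two points lies in a non-discrete interval.
\end{proof}

\begin{lem}\label{l:local}
{\em (i) Suppose that nontrivial translations $t_n\to0$ are locally in $G$ on $U\cap(U-t_n)$, where $U$ is an open interval. Then some group $\Gamma$ occurring on $U$ contains every affine map $\gamma$ that agrees with an element of $G$ on a subinterval of $U\cap\gamma^{-1}(U)$.

\noindent (ii) Every block containing a singular point contains such an interval $U$, with $\Gamma$ non-Abelian. Moreover, all singular points of $W$ are right-contracted.}
\end{lem}

\begin{proof}
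(i) Let $\mathcal P$ be the set of these maps $\gamma$. We claim that each of them is locally in $G$ on the whole of $U\cap\gamma^{-1}(U)$. Let $\rho$ be the ratio of $\gamma$, and write $\gamma(x)=\gamma(x+kt_n)-k\rho t_n$, with $k,n$ chosen so that $x+kt_n$ lies in the given subinterval. This proves the claim when $\rho=1$. In general, the translation $\rho t_n=\gamma t_n\gamma^{-1}$ belongs to $\mathcal P$ for large $n$. The claim thus holds for it, and then for $\gamma$ by the same formula.

Let $A$ be the group generated by the translations in $\mathcal P$. Each of these is a sum of arbitrarily small ones, as one sees by subtracting multiples of $t_n$. Hence $\mathcal P$ normalizes $A$. Reordering a sum of small translations shows that every $t\in A$ with $|t|<|U|$ lies in $\mathcal P$. Since $A$ is dense, any two elements of $\mathcal P$ can be composed inside $U$ after inserting such a $t$, so $\Gamma:=A\mathcal P$ is a group. Finally, let $\gamma'=t\gamma\in\Gamma$ send $x\in U$ into $U$. Choose $t'\in A$ with $x+t'\in U\cap\gamma^{-1}(U)$. Then $\gamma'=t''\gamma t'$ with $t''\in A$, and near $x$ this composition stays in $U$. Thus $\Gamma$ occurs on $U$.

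(ii) We may assume that the singular point $p$ lies in a non-discrete interval, with maps $g_n$. On one side of $p$, some $h\in G$ is a nontrivial homothety centered at $p$. On a fixed interval on that side, the commutators $[h,g_n]$ are translations tending to the identity. They are nontrivial because $g_n(p)\neq p$. Conjugating by a power of some $g_m$, we get such translations on a neighborhood $U$ of $p$. Every singular point of the block can be moved into $U$. It is then the center of a nontrivial homothety of $\Gamma$, whose germ belongs to $G$.
\end{proof}

\subsection{Expanding groups}

We now prove Proposition \ref{p:stray}. Suppose that $q$ is stray, and let $a\in G$ fix $q$ with $D^-a(q)<1$. By Lemma \ref{l:local}, $q\notin W$. Call a point {\em bad} if it is singular and right-contracted.

We claim that there is $J_1$ with the following property. For each $\rho>1$ there is $\delta>0$ such that, for each $x\in G\cdot q$, some $e\in G$ satisfies:
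\begin{itemize}
\item $D^+e(x)>1$, and the slopes of $e$ on $e^{-1}[e(x)-\delta,e(x)]$ are at least $\rho$;
\item $e$ has at most one break inside that interval, at a point that is not bad, with $|J|\leq J_1$.
\end{itemize}
By compactness, it suffices to treat the points $x$ near a given $y\in\overline{G\cdot q}$. Choose $e_y\in G$ with very large slopes at $y$. If $y$ is not singular, its jump is at most $J_0$. If $y$ is singular but not bad, composing with an element of the stabilizer makes the jump bounded without changing the right slope. In both cases $e=e_y$ works. If $y$ is bad, $e_y$ works for $x<y$. For $x>y$, choose $b\in G$ fixing $y$ and $\varepsilon>0$ such that $b$ and $e_y$ are affine and expanding on $[y,y+\varepsilon]$. Put $e=e_yb^j$, where $j$ is the last time before the orbit $b^j(x)$ leaves $[y,y+\varepsilon)$. Then $e$ is affine on $[y,x]$, and $e(x)-e(y)$ is bounded from below. (At an endpoint of $[0,1]$ only one side matters, and the same choices work.) This proves the claim.

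Fix a large $\rho$. Starting from $q_0=q$, the claim gives $q_{n+1}=e_n(q_n)$. Put
$$w_n=e_{n-1}\cdots e_0,\qquad x_n=w_n^{-1}(q_n-\delta),\qquad A_n=[x_n,x_{n+1}).$$
The $q_n$ are distinct, because $q$ is not right-contracted. If $q$ were the right endpoint of a component $V$ of $W$, the lengths $|w_n(V)|$ would tend to zero. But once smaller than $\delta$, they grow by a factor $\rho$ at each step. Hence every fundamental domain of $a$ just to the left of $q$ contains a point outside $W$.

Pulled back by $w_n$, the break of $e_n$ (if any) lies in $(x_{n+1},q)$. If $m_k$ counts those lying in $A_k$, then $m_0+\dots+m_k\leq k$. So the partial sums of $m_k-2$ tend to $-\infty$, and there are infinitely many $n$ such that
$$m_n+\dots+m_{n+k}\leq2(k+1)\quad\text{for all }k\geq0.$$
For such $n$, the slopes of $w_n$ on $A_{n+k}$ are within a factor $e^{2(k+1)J_1}$ of $D^+w_n(x_n)$. Moreover, $|w_n(A_{n+k})|\leq\delta\rho^{-k}$ and $|w_n(A_n)|\geq\delta/2$. Summing over $k\geq 1$ gives $q-x_{n+1}\leq C\rho^{-1}|A_n|$, with $C$ depending only on $J_1$. As $\rho$ is large, $A_n$ contains the twelve consecutive fundamental domains of $a$ that start at $x_n$, and $w_n$ is affine on four consecutive ones.

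Consequently, for suitable $k_n\geq0$, the maps $g_n=w_na^{k_n}$ are affine on a fixed union $I$ of three fundamental domains, with slopes bounded from above and below. By Lemma \ref{l:discrete}, two of them, $g_n$ and $g_m$, agree on $I$. They have no break at a bad point between $I$ and $q$. Moving to the right, they can only cease to agree at a bad point where their jumps differ. Hence they agree up to $q$, and $q_n=q_m$. This contradiction ends the proof. \qed

\section{On the arithmetic obstruction}\label{s:rigid}

In this section we prove Proposition \ref{p:rigid}. Let a non-Abelian group $\Gamma$ occur in $G$ on $U$, and let $\lambda>1$ be any of its ratios. The translation subgroup $A$ is dense. We may thus choose an affine coordinate such that $U\supset[-4,4]$ and $\Gamma$ contains $x\mapsto\lambda x$ and $x\mapsto x+1$.

\begin{lem}\label{l:exists}
{\em Some element of $G$ is the identity on exactly one side of a point of $(-1,1)$.}
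\end{lem}

\begin{proof}
Otherwise there is no such point in $V:=G\cdot U$, where all orbits are dense. Assume first that $V\neq\T$. The stabilizer of the component $V_0\supset U$ acts minimally on $V_0$. Its commutators are trivial near the ends of $V_0$, hence on $V_0$. A minimal Abelian group of homeomorphisms acts freely, and this contradicts the presence of the germ of $\lambda x$ at $0$.

If $V=\T$, each element of $G$ is determined by any of its germs. Let $a$ and $b_t$, for small $t\in A$, be the elements with germs $\lambda x$ and $x+t$ at $0$. Then $b_tb_{t'}=b_{t+t'}$ and $ab_ta^{-1}=b_{\lambda t}$ for small $t,t'$. These elements therefore generate a solvable group $H$, whose orbits are dense in $U$. An $H$-invariant probability measure vanishes near $0$, so $H\cdot U\neq\T$. The first argument now applies to $H$.
\end{proof}

Write $\|x\|=\dist(x,\Z)$. We use Pisot's theorem \cite[Chapter I]{Sal}: {\em if $\lambda>1$, $\beta\neq0$ and $\sum_n\|\beta\lambda^n\|^2<\infty$, then $\lambda$ is a Pisot number and $\beta\in\Q(\lambda)$.}

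Fix $\theta\in A$. Let $\varrho$ be the threefold convolution of $\mathbf 1_{[-1/2,1/2]}$ with itself, so that $\sum_{m\in\Z}\varrho(y+m)=1$. We define a Markov chain on $[-3/2,3/2]$. From $x$, choose $\xi\in\{0,1\}$ by a fair coin, and go to $y=\lambda x+\xi\theta+m$, $m\in\Z$, with probability $\varrho(y)$. Each step applies one of finitely many elements of $\Gamma$. Let $P$ be the transition operator.

\begin{lem}\label{l:walk}
{\em Unless $\lambda$ is a Pisot number and $\theta\in\Q(\lambda)$, the sequence $P^nf$ converges uniformly to a constant for every continuous function $f$.}
\end{lem}

\begin{proof}
It suffices to treat the functions $e_\omega(x)=e^{2\pi i\omega x}$, $\omega\in\R$. With $\sinc u=\sin(\pi u)/\pi u$, Poisson's formula gives
$$Pe_\omega=\sum_{k\in\Z}\sinc^3(k-\omega)\,\frac{1+e^{2\pi ik\theta}}2\,e_{\lambda k}.$$
Since $\sum_k\sinc^2(k-\omega)=1$, we may consider random integers $k_1,k_2,\dots$ with transition probabilities $\sinc^2(k_j-\lambda k_{j-1})$, where $\lambda k_0=\omega$. Then
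$$P^ne_\omega(x)=\mathbb E\big[z_1\cdots z_n\,e_{\lambda k_n}(x)\big],\qquad z_j:=\sinc(k_j-\lambda k_{j-1})\,\frac{1+e^{2\pi ik_j\theta}}2.$$
The state $0$ is absorbing. On the paths that reach it, the bracket is eventually independent of $n$ and $x$. By dominated convergence, it remains to show that $z_1\cdots z_n\to0$ on every other path.

If this fails, then $\sum(k_j-\lambda k_{j-1})^2$ and $\sum\|k_j\theta\|^2$ are finite. By the first condition, $k_j\lambda^{-j}$ has a limit $\beta$ and $(k_j-\beta\lambda^j)\in\ell^2$. As the path is not absorbed, $\beta\neq0$. Pisot's theorem, applied to $\beta$ and (if $\theta\neq0$) to $\beta\theta$, shows that $\lambda$ is a Pisot number and $\theta\in\Q(\lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rigid}]
Let $h$ conjugate $G$ to a group of $C^1$ diffeomorphisms, and suppose that the conclusion of Lemma \ref{l:walk} holds. For $\gamma\in\Gamma$, the function $c_\gamma=\log D(h\gamma h^{-1})\circ h$ is continuous on $U\cap\gamma^{-1}(U)$. Let $I_n(x)=[x,x+\lambda^{-n}]$. Along a path $x_{k+1}=\gamma_k(x_k)$ of the chain, $I_n(x_0)$ is mapped successively onto the intervals $I_{n-k}(x_k)$. By uniform continuity,
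$$-\log|h(I_n(x_0))|=\sum_{k<n}c_{\gamma_k}(x_k)+o(n),$$
uniformly over all paths. Take expectations, and apply Lemma \ref{l:walk} to the continuous function $f(x)=\mathbb E_x[c_{\gamma_0}(x)]$. We get $\alpha$ such that $|h([x,x+r])|=r^{\alpha+o(1)}$ as $r\to0$, uniformly in $x\in[-1,1]$. The same holds for $[x-r,x]$, with the same $\alpha$, and $\alpha\geq1$ because the total length is finite.

If $g$ fixes $y\in(-1,1)$, it follows that the derivative of $hgh^{-1}$ at $h(y)$ equals both $D^-g(y)^\alpha$ and $D^+g(y)^\alpha$. This contradicts Lemma \ref{l:exists}. Hence every ratio $\lambda>1$ of $\Gamma$ is a Pisot number, and $A\subset\Q(\lambda)$ in the corresponding coordinate. Pisot numbers do not accumulate at $1$ \cite{Sie}, so the group of ratios is cyclic. Taking for $\lambda$ its generator, we see that $\Gamma$ is of Pisot type.
\end{proof}

\section{On bounded discontinuities of the derivative}

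For a function $c\colon G\times\T\to\R$, put $\osc_c(g,y)=\limsup_{x\to y}|c(g,x)-c(g,y)|$. We call $c$ a {\em cocycle} if $c(gh,x)=c(g,hx)+c(h,x)$ everywhere.

\begin{prop}\label{p:soft}
{\em Let $G$ be a finitely generated group of bi-Lipschitz circle homeomorphisms. Suppose that there are a function $\psi\geq0$ with $e^\psi$ integrable and a cocycle $c$ such that:

\noindent (a) $c(g,x)=\log Dg(x)+\psi(gx)-\psi(x)$ almost everywhere;

\noindent (b) each $c(g,\cdot)$ is bounded, and continuous outside a finite set;

\noindent (c) $K:=\sup_{g,y}\osc_c(g,y)$ is finite.

\noindent Then $G$ is smoothable by an absolutely continuous conjugacy.}
\end{prop}

\begin{proof}
Let $\omega(c)$ be the maximum of $\osc_c(s,y)$ over $s\in\cG$ and $y\in\T$. Given $\varepsilon>0$, take $N>K/\varepsilon$ and put
$$u_y(x)=\max_{|g|\leq N}\big(c(g,x)-c(g,y)-\varepsilon|g|\big),$$
where $|g|$ is the word length. Then $u_y(y)=0$. For $x$ near $y$ we have $0\leq u_y(x)\leq K+1$, and the maximum is attained with $|g|<N$. The cocycle identity thus gives, for $s\in\cG$ and $x$ near $y$,
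\begin{equation}\label{e:soft}
\big|c(s,x)-c(s,y)+u_{sy}(sx)-u_y(x)\big|\leq\varepsilon.
\end{equation}
The function $u_y$ vanishes near $y$, unless $y$ belongs to the finite set $Y$ of discontinuities of the $c(g,\cdot)$ with $|g|\leq N$.

Let $\chi$ be a monotone Lipschitz function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty]$. For large $R$, put $\chi_y(x)=\chi(-R^{-1}\log|x-y|)$. As $s$ is bi-Lipschitz, $\chi_{sy}\circ s-\chi_y=O(1/R)$. Let
$$u=\sum_{y\in Y}\chi_yu_y,\qquad\psi'=\psi+u,\qquad c'(g,x)=c(g,x)+u(gx)-u(x).$$
The pair $(\psi',c')$ again satisfies (a), (b) and (c). If $R$ is large enough, \eqref{e:soft} yields
$$\omega(c')\leq\varepsilon,\qquad\sup_{s\in\cG,\,x}|c'(s,x)-c(s,x)|\leq\omega(c)+3\varepsilon,\qquad\int e^{\psi'}\leq\int e^\psi+\varepsilon.$$
Repeat this with $\varepsilon=2^{-k}$, $k\geq1$. The functions $\psi$ increase to a function $\psi_\infty$ with $e^{\psi_\infty}$ integrable, and the $c(s,\cdot)$ converge uniformly to continuous functions $c_\infty(s,\cdot)$. Let $h$ be an absolutely continuous circle homeomorphism with derivative proportional to $e^{\psi_\infty}$. By (a), $|hs(I)|=\int_Ie^{c_\infty(s,\cdot)}\,dh$ for every interval $I$. Hence $hsh^{-1}$ is a $C^1$ diffeomorphism.
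\end{proof}

Theorem \ref{t:pC1} follows by taking $\psi=0$ and $c(g,x)=\log D^+g(x)$. Condition (c) is then Lemma \ref{l:jumps}(ii), whose proof applies to piecewise $C^1$ maps.

\section{On the construction of smoothings}

We now prove Proposition \ref{p:flex}, by constructing $\psi$ and $c$ as in Proposition \ref{p:soft}. To make a singular point $y$ neutral, $\psi(x)$ should behave roughly like $-\log|x-y|$ near $y$, and such points may be dense. We first record the scales at which a point $x$ is close to a singular point, in a way that is almost invariant under $G$ (\S\S\ref{s:layers} and \ref{s:profiles}). Closeness is detected by looking only to the right of $x$, so that the record is not destroyed when $x$ is a break point. We then turn this record into the number $\psi(x)$ (\S\ref{s:queue}), and check the required properties (\S\S\ref{s:int} and \ref{s:end}).

\subsection{Layers}\label{s:layers}

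Choose a point $p$ in each singular orbit. There are three types:
\begin{itemize}
\item[(A)] $p\in W$;
\item[(B)] $p\notin W$, and some interval $(p,p+\varepsilon)$ is wandering or contained in $W$;
\item[(C)] all other points.
\end{itemize}
For each block containing singular points, we fix $U$ and $\Gamma$ as in Lemma \ref{l:local}, and we choose the representatives $p$ in $U$. Points of type (A) are right-contracted by that lemma. So are those of type (C), since they are not stray. In both cases, fix a contraction $a_p\in G$. Let $\mu\geq2$ bound all the numbers $1/D^+a_p(p)$, and put $\kappa=\mu^{-4}$.

Choose $\tau_0$ so large that $a_p$ is affine on $[p,p+e^{-\tau_0}]$, that this interval lies in $U$ for type (A), and that its interior is wandering or in $W$ for type (B). Let $I_p=p+e^{-\tau_0}[\kappa,1/\mu]$. For type (C), the interior of $I_p$ contains two points outside $W$ on the same orbit.

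Put $C_p(z,t)=z+e^{-t}[\kappa,1]$ for types (A) and (C), and $C_p(z,t)=z+e^{-t}[0,1]$ for type (B).

\begin{defi}
A {\em layer} with {\em center} $z$ and {\em depth} $t\geq1$ is a triple $(p,z,t)$ such that some $g\in G$ maps $C_p(p,\tau)$ affinely onto the {\em collar} $C_p(z,t)$, for some $\tau\geq\tau_0$. The layer $(p,z',t')$ is {\em $n$-linked} to $(p,z,t)$ if a single $g$ realizes both, with $\tau'\leq\tau\leq\tau'+2n$, and $g$ has no break at a singular point inside the convex hull of $C_p(p,\tau')\cup C_p(p,\tau)$.
\end{defi}

The center need not be $g(p)$, since $g$ may have breaks between $p$ and the collar. For types (A) and (C), composing with a power of $a_p$, we may always assume that $\tau\leq\tau_0+\log\mu$ (for a link, that $\tau'\leq\tau_0+\log\mu$). Then $g$ is affine on $I_p$.

Layers of types (B) and (C) are given {\em weight} $1$. Those of type (A) are too numerous, and we use the Pisot condition to select among them. Fix a block $W_1$ containing singular points, with its $U$ and $\Gamma$. By hypothesis, $\Gamma$ is of Pisot type, for a number $\lambda$.

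\begin{lem}\label{l:chart}
{\em There is a right-continuous map $\varphi\colon W_1\to U$, with locally finitely many affine pieces and with all its right germs in $G$, such that for each $g\in G$ we have $\varphi\circ g=\varphi$ outside a compact subset of $W_1$.}
\end{lem}

\begin{proof}
Every point of $W_1$ can be sent into $U$, which settles the case $W_1=\T$. Otherwise, let $V_0$ be the component containing $U$. The germs of its stabilizer at either end form a cyclic group. If not, this group of homotheties, which lies in the finitely generated group of slopes, would have rank at least two. Then $G$ would contain homotheties of ratios arbitrarily close to $1$ on a fixed subinterval of $V_0$. Conjugating them into $U$ would contradict the fact that the ratios of $\Gamma$ lie in $\lambda^\Z$. We may therefore define $\varphi$ on $V_0$ so that it is invariant under the group of germs near each end.

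The components of $W_1$ form one orbit. In its Schreier graph, delete the finitely many edges $(s,V)$ for which $s$ is not affine on $V$. Loops in the remaining graph act trivially. Hence there are $g_V\in G$ sending $V$ to $V_0$ such that $g_{sV}s=g_V$ on $V$ for every remaining edge. Put $\varphi=\varphi\circ g_V$ on $V$. Then $\varphi\circ s=\varphi$ holds on $V$ for the remaining edges, and near the ends of $V$ for the deleted ones.
\end{proof}

The germs $\varphi\circ s\circ\varphi^{-1}$, $s\in\cG$, give finitely many elements of $\Gamma$, and each $\varphi(p)$ is the center of a homothety of $\Gamma$. Let $\cO$ be the ring of integers of $\Q(\lambda)$. Choose the affine coordinate on the target of $\varphi$ so that these points, and the translation parts of these elements, lie in $\cO[1/\lambda]$. The same then holds for all $\varphi\circ g\circ\varphi^{-1}$, and for $\varphi(y)$ whenever $y\in W_1$ is singular.

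For $\xi\in\cO$, let $|\xi|_*$ be the largest modulus of its images under the other embeddings of $\Q(\lambda)$ (zero if $\lambda\in\Z$). A nonzero element of $\cO$ has norm of modulus at least $1$, so
\begin{equation}\label{e:meyer}
\{\xi\in\cO:|\xi|_*\leq2\}\ \text{ is uniformly discrete in }\R.
\end{equation}

Let $(p,z,t)$ be a layer with $p\in W_1$. Its weight is zero unless $[z-e^{-t},z+e^{-t}]\subset W_1$ and $\varphi$ agrees on the collar with an affine map $\hat\varphi$. In this case, let $k$ be the integer with $1\leq\lambda^ke^{-t}D\hat\varphi<\lambda$, and put $\xi=\lambda^k\hat\varphi(z)$. The weight is $\min\{1,(2-|\xi|_*)_+\}$ if $\xi\in\cO$, and zero otherwise.

\begin{lem}\label{l:count}
{\em Consider the layers of positive weight, with depth in $[t,t+1]$ and center in a given interval of length $e^{-t}$. The layers to which they are $n$-linked have at most $Cn$ distinct centers.}
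\end{lem}

\begin{proof}
Fix $p$. For type (B), linked layers have the same center, and collars with distinct centers have disjoint interiors.

For the other types, there are boundedly many possibilities for $g|_{I_p}$. For type (C), this is Lemma \ref{l:discrete}. For type (A), the collars lie in boundedly many affine pieces of $\varphi$. In each piece there are boundedly many centers by \eqref{e:meyer}, and the possible slopes of $g$ lie in a geometric progression, because $\varphi\circ g$ is given by an element of $\Gamma$. By Lemma \ref{l:jumps}(iii), two linking maps that agree on $I_p$ agree on the intersection of their hulls. If their parameters $\tau$ differ by at most $1$, the collars $C_p(p,\tau)$ overlap, so they give the same center.
\end{proof}

\begin{lem}\label{l:sing}
{\em There is $\eta\in(0,\kappa/2)$ such that, for each singular point $y$, the following holds at all depths larger than some $t_y$.

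\noindent (i) At each depth, $y$ is the center of a layer of weight $1$. The one of depth $t'$ is $n$-linked to the one of depth $t$ whenever $t'\leq t\leq t'+2n$.

\noindent (ii) If a layer $(p,z,t)$ has positive weight and $|z-y|\leq2\eta e^{-t}$, then $z=y$. Moreover, any $g$ linking it to another layer is affine on the whole hull. In particular, that layer also has center $y$.}
\end{lem}

\begin{proof}
(i) Use an element sending the representative of the orbit to $y$. For type (A), notice that $\lambda^k\varphi(y)\in\cO$ for large $k$, and $|\lambda^k\varphi(y)|_*\to0$.

(ii) We first show that $z=y$, according to the type of $p$.

For type (A), we have $y\in W_1$, and for large $t$ the collar lies in the affine piece of $\varphi$ to the right of $y$. The numbers $\lambda^k\hat\varphi(z)$ and $\lambda^k\varphi(y)$ belong to the set \eqref{e:meyer} and differ by at most $2\eta\lambda$. They are thus equal if $\eta$ is small.

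For type (B), suppose $z<y$. The singular point $y$ lies inside the collar, which is therefore not wandering. So $z$ is the left endpoint of the component of $W$ containing $y$, which is impossible for large $t$. Suppose $z>y$. Since $z$ is singular and outside $W$, the point $y$ is of type (C) if $t$ is large. The interior of the collar then contains two points outside $W$ on the same orbit, which is absurd.

For type (C), the collar contains two such points and lies in $(y,y+2e^{-t})$, so $y$ is of type (C). Send $y$ to its representative $p'$, and magnify by a power of $a_{p'}^{-1}$. We obtain an element of $G$ that is affine on $I_p$, with slope in a fixed compact subset of $(0,\infty)$, and whose affine extension sends $p$ within $C\eta$ of $p'$. There are finitely many such affine maps, by Lemma \ref{l:discrete}. So for small $\eta$, the image of $p$ is exactly $p'$.

The second assertion is obvious for type (B). For the other types, take a coordinate in which $p=0$ and the source collar is $[\kappa,1]$. Let $f$ be the affine extension of $g|_{[\kappa,1]}$, so that $f(0)=y$. Let $a_y\in G$ be a right contraction at $y$, of ratio $1/\nu\geq1/\mu$. The homothety $x\mapsto\nu x$ equals $f^{-1}a_y^{-1}f$, so it is locally in $G$ on $(\kappa,1/\nu)$. This interval contains a fundamental domain of $a_p$, which commutes with the homothety. Hence the homothety is locally in $G$ on $(0,1/\nu)$. The identity $f(x)=a_yf(\nu x)$ now shows inductively that $f$ is locally in $G$ on $(0,1)$. By Lemma \ref{l:jumps}(iii), $g=f$ on the hull.
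\end{proof}

\subsection{Profiles}\label{s:profiles}

Fix a Lipschitz function $\zeta\colon\R\to[0,1]$ that equals $1$ on $[-\eta/2,\eta/2]$ and vanishes outside $(-\eta,\eta)$. The {\em value} at $x$ of a layer $(p,z,t)$ is its weight times $\zeta(e^t(x-z))$. Let $P_n(x;t',t)$ be the supremum of the products of the values at $x$ of two layers of depths $t'$ and $t$, the first $n$-linked to the second (zero if there are none). For $n\geq1$, define
$$F_n(x,t)=\frac1n\int_{t-2n}^{t-n}P_n(x;t',t)\,dt'\in[0,1].$$
These functions have the following properties.
\begin{itemize}
\item[(F1)] $F_n(x,t)=0$ for $t\leq n$, and $|F_n(x,t)-F_n(x',t)|\leq Ce^t|x-x'|$.
\item[(F2)] For each interval $I$ of length $e^{-t}$, there is a set $Z$ of at most $Cn^2$ points such that $F_n(x,\tau)=0$ whenever $x\in I$, $\tau\in[t,t+n]$ and $\dist(x,Z)\geq e^{-\tau}$.
\item[(F3)] If $y$ is singular, then $F_n(y,t)=1$ for $t\geq t_y+2n$.
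\end{itemize}
The first is clear, and the third is Lemma \ref{l:sing}(i). For the second, the relevant depths $t'$ lie in $[t-2n,t]$, with centers within $e^{-t'}$ of $I$, and we apply Lemma \ref{l:count} on each unit range of $t'$.

The next lemma expresses almost invariance. It is essential that its bounds do not depend on $n$.

\begin{lem}\label{l:equiv}
{\em For each $g\in G$ there is a finite nonempty set $B_g$, containing the breaks of $g$, with the following property. Given $x$, let $b$ be a nearest point of $B_g$, write $|x-b|=e^{-T}$, and put
$$\sigma(t)=t-\log D^+g(b)\ \text{ for }t<T,\qquad\sigma(t)=t-\log D^+g(x)\ \text{ for }t\geq T.$$
Then
\begin{equation}\label{e:equiv}
|F_n(gx,\sigma(t))-F_n(x,t)|\leq E_n(t)+E_n'(t-T),
\end{equation}
where the last term is absent if $x=b$. The functions $E_n,E_n'\geq0$ depend only on $g$, $b$ and $n$. We have $\int E_n\leq C_g$, and $\int E'_n$ is bounded in terms of an upper bound for $|J(g,b)|$ alone.

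If $g$ fixes a singular point $y$, and $x\neq y$ is close to $y$, then \eqref{e:equiv} also holds with $|x-y|=e^{-T}$, with $\sigma(t)=t-\log Dg(x)$ for all $t$, and with $\int E_n'\leq C$ independently of $g$.}
\end{lem}

\begin{proof}
Let $B_g$ contain the breaks of $g$. For each of the finitely many maps $\varphi$, add to it the endpoints of the affine pieces of $\varphi$ and $\varphi\circ g$ that lie in a compact neighborhood (in $W_1$) of the set where these two maps differ. If a collar has no point of $B_g$ in its interior, then $g$ agrees on it with an affine map $\hat g$. We {\em transport} the layer $(p,z,t)$ to $(p,\hat g(z),t-\log D\hat g)$.

Put $J=|J(g,b)|$. Consider a layer with positive value at $x$, whose depth $t$ is larger than a suitable $t_g$ and satisfies $|t-T|\geq C+J$.

If $t>T$, then $g$ is affine on $[z-e^{-t},z+e^{-t}]$, which misses $B_g$. The transported layer has depth $\sigma(t)$, and the argument of $\zeta$ is unchanged when we replace $x$ by $gx$.

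If $t<T$, then $|z-b|\leq2\eta e^{-t}$, and the collar lies to the right of $b$. For types (A) and (C), this is because $2\eta<\kappa$. For type (B), all collars containing $b$ in their interior have the same center, so they have bounded depth. Thus $\hat g$ is the right germ of $g$ at $b$. The transported layer again has depth $\sigma(t)$, and the argument of $\zeta$ changes by at most $e^{J+t-T}$.

In both cases the weight changes by at most $C_g\rho^t$, for a fixed $\rho<1$. Only type (A) needs checking. The condition $[z-e^{-t},z+e^{-t}]\subset W_1$ is preserved; in the second case, it just means that $b\in W_1$. If $\varphi\circ g=\varphi$ on the collar, then $\xi$ is unchanged. Otherwise, $\varphi\circ g=\lambda^i\varphi+d$ on the collar, with $(i,d)$ in a finite subset of $\Z\times\cO[1/\lambda]$, and $k\log\lambda\geq t-C_g$. Then $\xi$ is replaced by $\xi+\lambda^{k-i}d$. The added term lies in $\cO$ for large $t$, and it is exponentially small for $|\cdot|_*$ because $\lambda$ is a Pisot number.

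Links between such layers are also preserved. Indeed, the hull of the two collars contains no point of $B_g$ other than $b$, and if $b$ is singular, the hull lies to the right of $b$ by Lemma \ref{l:sing}(ii). Therefore, for $t'\leq t$,
\begin{equation}\label{e:P}
P_n(gx;\sigma(t'),\sigma(t))\geq P_n(x;t',t)-E(t')-E(t),
\end{equation}
where $E(t)=C_g\rho^t\mathbf 1_{t\geq0}+Ce^{J-|t-T|}$. The constants are chosen so that $E\geq1$ at the excluded depths. Now average over $t'\in[t-2n,t-n]$. The discontinuity of $\sigma$ costs a further $CJ/n$, and only when $T\leq t\leq T+2n$. This gives one half of \eqref{e:equiv}, with the stated bounds by Fubini's theorem. Transporting layers by $g^{-1}$ gives the other half.

For the last assertion, let $t'\geq t_y$ and $n\leq t-t'\leq2n$. By Lemma \ref{l:sing}, $P_n(x;t',t)$ equals $1$ if $t\leq T-C$, and it equals $0$ if $t'\leq T-C$ and $t\geq T+C$. The same holds at $gx$, with $\sigma(T)$ in place of $T$. Pairs with $t'\geq T+C$ are transported as above. Hence \eqref{e:P} and its converse hold with $J$ replaced by $0$, and we conclude as before.
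\end{proof}

\subsection{The density}\label{s:queue}

The integral of $F_n(x,\cdot)$ would have the right behavior near singular points, but it may be infinite almost everywhere. We compensate for this by subtracting a uniformly convergent series of local terms. Fix a large integer $n_0$, and put
$$n_j=n_0^{3^j},\qquad N_j=n_0+\dots+n_{j-1}\leq2n_j^{1/3},\qquad\varepsilon_j=n_j^{-1/2},\qquad\theta_j=1-2^{-j-1}.$$
Let $\alpha_0=\theta_0$ and $\alpha_{j+1}=\theta_{j+1}-\theta_j+\varepsilon_j$. Then $\sum\alpha_j\leq2$ and
\begin{equation}\label{e:one}
\sum_j\alpha_j-\sum_j\varepsilon_j=1.
\end{equation}

A {\em profile} is a sequence $f=(f_j)_{j\geq0}$ of measurable functions $\R\to[0,1]$ vanishing for $t<0$. Starting with $Q_0=0$, define
$$R_j=Q_j+\alpha_jf_j,\qquad M_j(t)=\frac1{n_j}\int_t^{t+n_j}R_j,\qquad S_j=\min\{M_j,\varepsilon_j\},\qquad Q_{j+1}=M_j-S_j.$$
Thus, at stage $j$, new mass is added and spread towards smaller $t$. Then a density at most $\varepsilon_j$ is removed, and the rest passes to the next stage. By induction, $0\leq R_j\leq\theta_j$. Moreover, $R_j(t)$ depends only on $f_0,\dots,f_j$ on $[t,t+N_j]$; in particular, it vanishes for $t<-N_j$.

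Put $v(f)=\sum_j(\alpha_jf_j-S_j)$. Call $f$ {\em finite} if all the $f_j$ vanish outside a common interval $[0,L]$. In this case $M_j\leq2L/n_j$, so $Q_j=0$ for large $j$, and all the mass is eventually removed. We may then define
$$\Psi(f):=\int_0^\infty v(f)=\sum_j\int_{-\infty}^0S_j\ \geq0.$$

\begin{lem}\label{l:Psi}
{\em For finite profiles, the following hold.

\noindent (i) $\Psi$ is nondecreasing, and $|\Psi(f)-\Psi(f')|\leq\sum_j\alpha_j\|f_j-f_j'\|_{L^1}$.

\noindent (ii) For $a\geq0$, we have $\Psi(f)=\int_0^av(f)+\Psi(f^a)$, where $f^a(t)=f(a+t)$ for $t\geq0$.

\noindent (iii) Inserting or deleting a time interval of length $\ell$, at the same place in all the $f_j$, changes $\Psi$ by at most $C\ell$.}
\end{lem}

\begin{proof}
All the operations are monotone. Averaging does not increase $L^1$ distances, and for two profiles we have $|\Delta S_j|+|\Delta Q_{j+1}|=|\Delta M_j|$. This gives (i). Assertion (ii) holds because $v(f)(t)$ depends only on $f|_{[t,\infty)}$.

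For (iii), by (i) it suffices to insert zeros at a time $T$. Let $f''=f\mathbf 1_{[T,\infty)}$ and $f'=f-f''$, so that the insertion shifts $f''$ by $\ell$. This changes $\Psi(f'')$ by at most $\ell\sum\varepsilon_j$. The differences $R_j(f)-R_j(f'')$ and $S_j(f)-S_j(f'')$ are supported in $(-\infty,T]$. They obey the same recursion as above, with input $f'$, and with $\varepsilon_j$ replaced by the function
$$\varepsilon_j'=\big(\varepsilon_j-M_j(f'')\big)_+.$$
The argument for (i) shows that shifting these functions by $\ell$ changes $\Psi(f)-\Psi(f'')$ by at most $2\ell\sum_jV_j$, where $V_j$ is the total variation of $\varepsilon_j'$ on $(-\infty,T]$. Now the derivative of $M_j(f'')$ is at least $-R_j(f'')/n_j$, and $\int_{-\infty}^TR_j(f'')\leq N_j$. So the positive variation of $\varepsilon_j'$ on $(-\infty,T]$ is at most $N_j/n_j$. Hence $V_j\leq\varepsilon_j+2N_j/n_j$, which is summable.
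\end{proof}

To a point $x$ we associate the profile $f_x=(F_{n_j}(x,\cdot))_{j\geq0}$, and we put
$$\psi^L(x)=\Psi\big(f_x\mathbf 1_{[0,L]}\big),\qquad\psi(x)=\lim_{L\to\infty}\psi^L(x)\in[0,\infty].$$

\subsection{Integrability}\label{s:int}

\begin{lem}\label{l:int}
{\em If $n_0$ is large enough, then $e^\psi$ is integrable.}
\end{lem}

\begin{proof}
Here the constants do not depend on $n_0$, and $\avg_I$ denotes the average over $x\in I$. All quantities refer to the profile $f_x$. Put $\beta_j=1/\theta_j$ and
$$X_j(t)=\int_t^{t+n_j}R_j,\qquad Y_j(t)=\big(X_j(t)-\sqrt{n_j}\big)_+=n_jQ_{j+1}(t).$$
By (F1) and the $L^1$ estimate used for Lemma \ref{l:Psi}(i), $X_j(t)$ varies by at most $C+N_j$ when $x$ ranges over an interval of length $e^{-t-n_j}$. We show by induction that, for $t\geq0$ and $|I|=e^{-t}$,
\begin{equation}\label{e:ind}
\avg_I\exp\Big(\beta_j\int_t^{t+n_j}Q_j\Big)\leq2.
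\end{equation}

This is trivial for $j=0$. Assume it holds for $j$, and let $Z$ be given by (F2) for $n=n_j$. For $x\in I$, let $l$ be the largest integer in $[0,n_j]$ with $\dist(x,Z)\leq e^{-t-l}$, or $l=0$ if there is none. Then $R_j=Q_j$ on $[t+l+1,t+n_j]$. Since $\beta_jR_j\leq1$, we get
$$\beta_jX_j(t)\leq l+1+\beta_j\int_{t+l}^{t+l+n_j}Q_j.$$
The points with a given $l$ are covered by $Cn_j^2$ intervals of length $e^{-t-l}$. Applying \eqref{e:ind} to these intervals and summing over $l$ gives $\avg_Ie^{\beta_jX_j(t)}\leq Cn_j^3$. Therefore, for a suitable $C'$,
\begin{equation}\label{e:tail}
\avg_I\exp\Big(\beta_j\big(X_j(t)+C+N_j-\sqrt{n_j}\big)\Big)\leq\delta_j:=\exp\big(-\beta_j\sqrt{n_j}+C'n_j^{1/3}\big).
\end{equation}
This also holds for $t<0$ with $I=\T$, because then $X_j(t)\leq N_j+X_j(0)$.

The integral of $Q_{j+1}$ over $[t,t+mn_j]$ is the mean over $s\in[0,n_j]$ of $\sum_{k<m}Y_j(t_k)$, where $t_k=t+s+kn_j$. Fix $s$, and take nested partitions $\mathcal I_k$ of $I$ into intervals of lengths between $e^{-t_k}/2$ and $e^{-t_k}$ (the trivial partition if $t_k<0$). Replace $Y_j(t_k)$ by its supremum on each atom of $\mathcal I_{k+1}$. By \eqref{e:tail}, the exponential of $\beta_j$ times this function has average at most $1+2\delta_j$ on each atom of $\mathcal I_k$. Successive conditioning and Jensen's inequality now give
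\begin{equation}\label{e:prod}
\avg_I\exp\Big(\beta_j\int_t^{t+mn_j}Q_{j+1}\Big)\leq(1+2\delta_j)^m.
\end{equation}
Taking $m=n_j^2$ proves \eqref{e:ind} for $j+1$, since $\beta_{j+1}\leq\beta_j$ and $n_0$ is large.

Next, let $\Lambda_j=\int_{-\infty}^{n_j}R_j$. By (F1), $\Lambda_j=\int_{-n_j}^{n_j}Q_j$; in particular, $\Lambda_0=0$. By \eqref{e:prod}, the integral over $\T$ of $e^{\Lambda_{j+1}}-1$ is at most $Cn_j^2\delta_j$. If $\Lambda_{j+1}>0$, then $X_j(t)>\sqrt{n_j}-1$ for some integer $t$ with $|t|\leq n_{j+1}$. By \eqref{e:tail}, this happens on a set of measure at most $Cn_j^3\delta_j$. Hence
\begin{equation}\label{e:last}
\int_{\{\Lambda_{j+1}>0\}}e^{\Lambda_{j+1}}\,dx\leq Cn_j^3\delta_j.
\end{equation}

Finally, consider the truncated profile $f_x\mathbf 1_{[0,L]}$. Its numbers $\Lambda_i$ are at most those of $f_x$, and they vanish for large $i$. If $\Lambda_i=0$, then $S_i$ vanishes at negative times. So either $\psi^L(x)=0$, or there is a last index $j+1$ with $\Lambda_{j+1}>0$, and then
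$$\psi^L(x)\leq\Lambda_{j+1}+\sum_{i\leq j}\varepsilon_iN_{i+1}\leq\Lambda_{j+1}+\sqrt{n_j}+Cn_j^{1/3}.$$
Together with \eqref{e:last}, this yields
$$\int e^\psi\leq1+\sum_j\exp\big(-(\beta_j-1)\sqrt{n_j}+Cn_j^{1/3}\big).$$
The series converges, because $\beta_j-1\geq2^{-j-1}$.
\end{proof}

\subsection{End of the proof}\label{s:end}

Put $H(x,a)=\int_0^av(f_x)$. The series defining $v$ converges uniformly, and each of its terms depends on a bounded time window. Hence $H$ is continuous in $x$, and it is the limit of the corresponding integrals for the truncated profiles.

Fix $g$ and $x$, let $b$ and $T$ be as in Lemma \ref{l:equiv}, and write $\ell_x=\log D^+g(x)$. Put
$$\Delta^L=\psi^{L-\ell_x}(gx)-\psi^L(x),\qquad r(a,T)=\sum_j\alpha_j\int_a^\infty\big(E_{n_j}(t)+E_{n_j}'(t-T)\big)\,dt.$$
Since the bounds of Lemma \ref{l:equiv} are uniform in $n$, dominated convergence shows that $r(a,T)\to0$ as $a\to\infty$. This holds uniformly for bounded $T$, and also for $T=\infty$. If $a$ is large, and either $a>T$ or $x=b$, then Lemma \ref{l:Psi}(i),(ii) and \eqref{e:equiv} give
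$$\limsup_{L\to\infty}\big|\Delta^L-\big(H(gx,a-\ell_x)-H(x,a)\big)\big|\leq r(a,T).$$
Thus the following two limits exist for every $x$, and they coincide:
\begin{equation}\label{e:d}
d(g,x):=\lim_{L\to\infty}\Delta^L=\lim_{a\to\infty}\big(H(gx,a-\ell_x)-H(x,a)\big).
\end{equation}
We put $c(g,x)=\log D^+g(x)+d(g,x)$, and we check the hypotheses of Proposition \ref{p:soft}.

The first expression in \eqref{e:d} shows that $c$ is a cocycle. It also gives (a), since $\psi$ is finite almost everywhere by Lemma \ref{l:int}. The second limit is locally uniform outside $B_g$, so $c(g,\cdot)$ is continuous there. By \eqref{e:equiv}, the profile of $gx$ is obtained from that of $x$ by two insertions or deletions of bounded length, at times $0$ and $T$, and a bounded $L^1$ perturbation. So $c(g,\cdot)$ is bounded by Lemma \ref{l:Psi}, and (b) holds.

It remains to prove (c). Fix $b\in B_g$ and a large $a$, and let $x$ be so close to $b$ that $T$ is much larger than $a$. By the three parts of Lemma \ref{l:Psi},
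$$\big|d(g,x)-\big(H(gx,a-\ell_b)-H(x,a)\big)\big|\leq r(a,\infty)+2\sup_n\int E_n'+C|J(g,b)|.$$
Let $x\to b$, and then $a\to\infty$. We obtain a constant $K_1$ such that
\begin{equation}\label{e:K1}
\osc_c(g,y)\leq K_1\quad\text{whenever }|J(g,y)|\leq J_0.
\end{equation}

Next, suppose that $g$ fixes a singular point $y$. By (F3) and \eqref{e:one}, $v(f_y)(t)\to1$ as $t\to\infty$. Hence $H(y,a-\ell)-H(y,a)\to-\ell$ for every $\ell$. In particular, $c(g,y)=0$. For $x\neq y$ close to $y$, the last assertion of Lemma \ref{l:equiv} gives
$$\big|d(g,x)-\big(H(gx,a-\ell_x)-H(x,a)\big)\big|\leq r(a,\infty)+C.$$
Let $x\to y$ from one side, where $\ell_x$ is constant, and then let $a\to\infty$. We get $\limsup_{x\to y}|c(g,x)|\leq C$. Thus $\osc_c(g,y)\leq C$, with a constant that does not depend on $g$ or $y$.

Finally, given any $g$ and $y$, write $g=g_1g_0$ as in Lemma \ref{l:jumps}(ii). The cocycle identity gives $\osc_c(g,y)\leq\osc_c(g_1,y)+\osc_c(g_0,y)$. The first term is at most $K_1$ by \eqref{e:K1}. So is the second if $y$ is not singular, and otherwise it is at most $C$. This proves (c). Proposition \ref{p:soft} now gives Proposition \ref{p:flex}, which completes the proofs of Theorems \ref{t:exp} and \ref{t:main}. \qed

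\end{document}
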